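\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator*{\Ave}{Ave}

\title{The dual of BV fails the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $d\ge2$ the dual of the space $\BV(\R^d)$ of functions of bounded variation does not have the approximation property. The same holds for the duals of $\mathrm{SBV}$ and of the Sobolev spaces $W^{k,1}$, on every open set. It follows that $\BV$ and $W^{1,1}$ fail the uniform approximation property, and that the space of Lipschitz functions on the plane fails the approximation property.
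\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

This paper concerns the dual of the space of functions of bounded variation. The spaces $\BV$ and $W^{1,1}$ embed naturally into $L^1$-spaces, and much of their Banach space theory asks which properties of $L^1$ survive the gradient constraint. In two or more variables they are not isomorphic to $L^1$-spaces \cite{Kis} and have no local unconditional structure \cite{PW}.

Kazaniecki, Tselishchev and Wojciechowski \cite{KTW} showed that weak convergence in $\BV$ forces norm convergence of the jump parts. They were aiming at the Dunford--Pettis property, and they noted how poorly the geometry of $\BV^*$ is understood. The failure of the Dunford--Pettis property has since been announced by Nazarov, in joint work with Kazaniecki and Wojciechowski (see the account in \cite{Pham}). Pham \cite{Pham} proved that $W^{k,1}(\T^d)$ contains a complemented copy of $\ell^2$ exactly when $d\ge4$.

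With regard to finite rank approximation, these spaces have so far resembled $L^1$. The bounded approximation property of $W^{1,1}(\R^d)$ is elementary, and that of $\BV(\R^d)$ is a theorem of Alberti, Cs\"ornyei, Pe{\l}czy\'nski and Preiss \cite{ACPP}. We show that the resemblance ends at the first dual (Theorem~\ref{main}). Thus $\BV^*$ and $W^{-1,\infty}$ are, like the algebra $B(H)$ \cite{Sz}, classical spaces without the approximation property. So is the space of Lipschitz functions on the plane (Corollary~\ref{lip}). To the best of our knowledge these questions were open.

The proof follows Enflo's method of traces \cite{Enflo}. We apply it to a martingale model of gradients, related to the models of \cite{ASW,Pham2}, and return to Euclidean space in the last section.

\subsection{Basic definitions and formulation of the main result}

All spaces are real. A Banach space has the \emph{approximation property} (AP) if its identity can be approximated by finite rank operators uniformly on each compact set. For an open set $\Omega\subset\R^d$, the space $\BV^k(\Omega)$ consists of those $u\in W^{k-1,1}(\Omega)$ for which $D^ku$ is a finite measure. Its norm is $\|u\|_{W^{k-1,1}}+|D^ku|(\Omega)$, and $\BV=\BV^1$. The closed subspace $\mathrm{SBV}\subset\BV$ consists of the functions whose gradients have no Cantor part.

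\begin{theorem}\label{main}
Let $d\ge2$, $k\ge1$, and let $\Omega\subset\R^d$ be open and nonempty. If the inclusion $W^{k,1}_0(\Omega)\to\BV^k(\Omega)$ factors through a Banach space $X$, then $X^*$ fails AP. In particular, the duals of $\BV(\Omega)$, $\mathrm{SBV}(\Omega)$, $\BV^k(\Omega)$, $W^{k,1}(\Omega)$ and $W^{k,1}_0(\Omega)$ fail AP.
\end{theorem}

\textbf{Remark 1.} The condition $d\ge2$ is needed. On an interval all the listed spaces are isomorphic to $L^1$-spaces, so their duals have AP.

\textbf{Remark 2.} A space has the \emph{uniform approximation property} if each $n$-dimensional subspace is fixed pointwise by an operator whose norm is bounded by a constant and whose rank is bounded in terms of $n$. This property passes to the dual \cite{Hei}. Hence all the spaces in Theorem~\ref{main} fail it, and the result of \cite{ACPP} has no uniform version.

\begin{corollary}\label{lip}
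For $d\ge2$, the space of bounded divergence-free vector fields on $\R^d$ and the space $\mathrm{Lip}_0(\R^d)$ of Lipschitz functions vanishing at the origin fail AP.
\end{corollary}

\begin{proof}
Let $X$ be the closure of $\{\nabla u:u\in C_c^\infty(\R^d)\}$ in $L^1(\R^d;\R^d)$. By the Sobolev inequality, Theorem~\ref{main} applies to $X$ with $\Omega$ a ball. We have $X^*=L^\infty(\R^d;\R^d)/Y$, where $Y$ is the space of bounded divergence-free fields. Identify $L^\infty(\R^d;\R^d)$ with a space $C(K)$. We show that the failure of AP passes from $C(K)/Y$ to $Y$; for the bounded approximation property this is due to \cite{FJP}.

Grothendieck's criterion \cite[Theorem 1.e.4]{LT} gives $\mu_i\in Y^\perp$ and $g_i\in C(K)$ such that
\[
\sum\|\mu_i\|\|g_i\|<\infty,\qquad \sum\mu_i(g_i)\ne0,\qquad \sum\mu_i(f)g_i\in Y\quad(f\in C(K)).
\]
Put $\mu=\sum\|g_i\||\mu_i|$ and $G=\sum\frac{d\mu_i}{d\mu}g_i\in L^1(\mu;C(K))$. Since $\int fG\,d\mu\in Y$ for all $f$, the function $G$ takes values in $Y$ almost everywhere. Therefore $G=\sum h_iy_i$ with $y_i\in Y$ and $\sum\|h_i\|_{L^1(\mu)}\|y_i\|<\infty$. The tensor $\sum(h_i\mu)|_Y\otimes y_i$ induces the zero operator on $Y$, and its trace is $\int G(x)(x)\,d\mu(x)=\sum\mu_i(g_i)\ne0$. So $Y$ fails AP.

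For $d=2$, rotation by a right angle identifies $Y$ with the space of gradients of Lipschitz functions. Finally, $\mathrm{Lip}_0(\R^2)$ is complemented in $\mathrm{Lip}_0(\R^d)$.
\end{proof}

From now on $d$ and $k$ are fixed, and the constants implicit in $\lesssim$ and $O(\cdot)$ depend only on them. The symbol $\Ave$ denotes an arithmetic mean.

\section{Scheme of proof and a martingale model}

Let $\omega$ be a Brownian path on $[0,1]$, with filtration $(\cF_t)$. Unless a domain is indicated, $L^p$ refers to Wiener measure. Each $f\in L^2$ can be written as $f=\E f+\int_0^1\dot f\,d\omega$ with a unique predictable process $\dot f$. We say that $f$ is \emph{carried} by a set $E\subset[0,1]$ if $\dot f=0$ off $E$. This holds, for example, if $f$ depends only on the increments of $\omega$ in $E$.

A \emph{slope} is a Borel function $\psi:[0,1]\to[0,1]$. For $f\in L^2$, $z\in L^\infty$ and a family $\Psi$ of slopes, put
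\begin{gather*}
T_\psi f=\int_0^1\psi\dot f\,d\omega,\qquad \|f\|_\psi=\|f\|_1+\sum_{e=1}^k\|T_{\psi^e}f\|_1,\\
\|z\|^*_\Psi=\sup\{\E fz:\ \psi\in\Psi,\ \|f\|_\psi\le1\}\le\|z\|_\infty .
\end{gather*}
For $k=1$ the pair $(f,T_\psi f)$ models a planar gradient. Time corresponds to scale, and the oscillation at time $t$ has direction $(1,\psi(t))$.

Burkholder's inequality \cite{Bur} says that $\|T_\psi f\|_p\le(p'-1)\|\psi\|_\infty\|f\|_p$ for bounded $\psi$, where $1<p\le2$ and $p'=p/(p-1)$. Suppose that $f$ is carried by a set on which the slope $\psi$ oscillates by at most $w$. Subtracting a constant from each $\psi^e$, we get
\begin{equation}\label{narrow}
\|f\|_\psi\lesssim(1+wp')\|f\|_p .
\end{equation}

A \emph{kernel} is a finite sum $\Theta=\sum f_i\otimes z_i$ with $f_i,z_i\in L^\infty$. We also regard it as the function $\sum f_i(\omega)z_i(\omega')$ of two paths. Put
\[
\|\Theta\|_{\phi,\Psi}=\inf\sum\|f_i\|_\phi\|z_i\|_\Psi^*,
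\]
where the infimum is over all such representations. The model version of Theorem~\ref{main} is the following.

\begin{theorem}\label{model}
There are a slope $\phi$, step slopes $\phi_j$ converging to it uniformly, and finite orthogonal systems $\cY_j\subset L^\infty$ of mean zero functions $(j\ge2)$ with the following properties, where $\Theta_j=\Ave_{Y\in\cY_j}Y\otimes Y$.
\begin{enumerate}
\item[(i)] $\frac12\le\E Y^2\le1$ for $Y\in\cY_j$, and $(\#\cY_j)^{-1/2}\max_{Y\in\cY_j}\|Y\|_\infty\to0$.
\item[(ii)] $\sum_j\|\Theta_j-\Theta_{j+1}\|_{\phi,\{\phi_i:\,i>j\}}<\infty$.
\item[(iii)] $\sum_j\|\Theta_j\|_{\phi,\{\phi_j\}}<\infty$.
\end{enumerate}
\end{theorem}

Here is the idea. The kernel $\Theta_j$ measures the correlation between increments of the input and the output of an operator, at a certain resolution in time. Divide time into many classes on which the slope is almost constant. A Riesz product on one class has bounded norm. On the other hand, a vector martingale of bounded norm can rarely drift in two separated directions at once. So a bounded operator essentially sends each class to a single class.

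A product of increments belongs to the class of its latest factor, and therefore the operator also respects the order of time. We arrange the classes in a pattern that has no long increasing self-matching away from the diagonal. The correlation then survives when the resolution is refined, which is impossible for an operator of finite rank unless the correlation is small.

We construct the model in Section~\ref{construction}. The analytic part of this argument is in Section~\ref{reduction}, and the combinatorial part is in Section~\ref{single}.

\section{Construction of the slopes}\label{construction}

The pattern we need is a variant of the self-matching strings of Haeupler and Shahrasbi \cite{HS}. Write $[m]=\{1,\dots,m\}$.

\begin{lemma}\label{string}
Let $q$ be large and let $m\ge q^3$ be a multiple of $q$. There is a colouring $c:[m]\to[q]$, using all colours equally often, with the following property. If $\sigma:[q]\to[q]$ is any map and
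\[
a_1\le\dots\le a_\ell,\qquad b_1<\dots<b_\ell,\qquad a_i\ne b_i,\qquad c(b_i)=\sigma(c(a_i))\quad(i\le\ell),
\]
then $\ell\le mq^{-1/3}$.
\end{lemma}

\begin{proof}
Choose the colours independently and uniformly. A longer sequence contains $\ell_0=\lceil mq^{-1/3}/2\rceil$ pairs with the same sign of $b_i-a_i$. Fix $\sigma$ and these pairs. Reveal the colours from left to right if the sign is positive, and from right to left otherwise. This shows that the $\ell_0$ equalities hold with probability $q^{-\ell_0}$. Hence the property fails with probability at most
\[
2q^q\binom{2m}{\ell_0}^2q^{-\ell_0}\le2q^q(16e^2q^{-1/3})^{\ell_0}<(m+1)^{-q}.
\]
There are at most $(m+1)^q$ possible vectors of colour frequencies, and the constant vector is the most likely one. So some colouring meets both requirements.
\end{proof}

We make no attempt to economize on exponents. Let $q_1$ be a sufficiently large integer, and put
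\[
r=10^8,\qquad\gamma=10^4,\qquad q_{j+1}=q_j^{10},\qquad Q_j=q_j^r,\qquad m_j=Q_j^{1/10}.
\]
For $l\ge1$ let $j(l)=\lceil l/r\rceil$. Expand $t\in[0,1)$ in the mixed base whose $l$-th digit has $m_{j(l)}$ values, and colour these values with $q_{j(l)}$ colours by Lemma~\ref{string}. An \emph{interval of generation $l$} is obtained by fixing the first $l$ digits. Let $c_j(t)\in\{0,\dots,Q_j-1\}$ encode the colours of the $r$ digits with $j(l)=j$. Define
\begin{equation}\label{slopes}
\phi=\sum_{i\ge1}Q_i^{-\gamma}c_i,\qquad
\phi_j=\sum_{i\le j}Q_i^{-\gamma}c_i+\frac{Q_j^{-\gamma}}{2Q_{j+1}}\,c_{j+1}.
\end{equation}
Clearly $\phi_j\to\phi$ uniformly. For $j\ge2$ and $l\ge(j-1)r$, the number of intervals of generation $l$ with any prescribed colours of the first $l$ digits is at least
\begin{equation}\label{many}
(m_{j-1}/q_{j-1})^r\ge Q_j^{30\gamma}.
\end{equation}

For a set $E$ of positive measure let $g_E=|E|^{-1/2}\int_Ed\omega$. Let $\tau_l$ be the nearest point projection of $\R$ onto $[-\log q_{j(l)},\log q_{j(l)}]$. For an interval $I$, let $E_I$ be the image of $E$ under the increasing affine map of $[0,1]$ onto $I$. Similarly, $f_I$ denotes the function $f$ evaluated at the rescaled Brownian path on $I$. We use the same notation for kernels.

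The colours of the digits $l+1,\dots,(j(l)+1)r$ divide each interval $I$ of generation $l$ into sets $C_I$, $C\in\cC_l$. Here $\cC_l$ is a partition of $[0,1]$ into sets of equal measure, and it does not depend on $I$. Put
\[
Y^{l}=(\#\cC_l)^{-1/2}\sum_{C\in\cC_l}\tau_l(g_C),\qquad
\theta_l=\Ave_{I\text{ of generation }l}Y^l_I\otimes Y^l_I .
\]
Let $\cY_j$ consist of the functions $Y^l_I$ with $l=(j-1)r$, so that $\Theta_j=\theta_{(j-1)r}$. These functions are independent, have mean zero, and are bounded by $Q_j^{1/2}\log q_j$. Their variances lie in $[\frac12,1]$. Together with \eqref{many}, this proves Theorem~\ref{model}(i).

\section{Reduction to a single interval}\label{reduction}

\subsection{Regular measures}

Let $N\ge10$ be an integer, and let $\cA,\cB$ be finite partitions of $[0,1]$. Let $\cH,\cZ$ be two families of at most $N$ functions each, all bounded by $N$ at every path. Assume that $\E z=0$ and $\int_0^1\dot z^2\,dt\le N^2$ a.s.\ for $z\in\cZ$. Call $z,z'\in\cZ$ \emph{disjoint} if they are carried by complementary unions of members of $\cB$.

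A finitely supported probability measure $\nu$ on pairs of paths is \emph{regular} if the following two conditions hold.
\begin{enumerate}
\item[(R1)] $|\nu(f\otimes1)-\E f|\le1/N$ for all $f\in\cH$.
\item[(R2)] $\min\{|\nu(f\otimes z)|,|\nu(f'\otimes z')|\}\le1/N$ whenever $z,z'\in\cZ$ are disjoint and either $f=f'=1$, or $f,f'\in\cH$ have mean zero and are carried by the same member of $\cA$.
\end{enumerate}

\begin{lemma}\label{transfer}
Let $\Delta$ be a sum of at most $N$ kernels $f\otimes z$ with $f\in\cH$ and $|z|\le N$. Suppose that $|\nu(\Delta)|\le\eta$ for all regular $\nu$. Let $0<s\le1$, and let $\cI$ be a finite family of disjoint intervals such that:
\begin{enumerate}
\item[(a)] $\phi$ oscillates by at most $N^{-64}$ on $\bigcup_{I\in\cI}I$;
\item[(b)] $\phi$ oscillates by at most $s^2N^{-64}$ on $\bigcup_{I\in\cI}A_I$, for each $A\in\cA$;
\item[(c)] for each $\psi\in\Psi$, the sets $\psi(\bigcup_{I\in\cI}B_I)$, $B\in\cB$, are at mutual distance at least $s$;
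\item[(d)] $\#\cI\ge s^{-2}N^{64}$.
\end{enumerate}
Then $\|\Ave_{I\in\cI}\Delta_I\|_{\phi,\Psi}\lesssim\eta+1/N$.
\end{lemma}

The proof uses the next lemma, which limits drift in two directions. As in \cite{ASW,Pham2}, the estimate comes from the growth of the norm of a vector martingale. It is proved in Section~\ref{proofdrift}.

\begin{lemma}\label{drift}
Let $\psi$ be a slope, let $S,S'\subset[0,1]$ be at distance at least $s$, and let $0\le t_0<\dots<t_u\le1$. For $1\le i\le u$ let $y_i$ and $y_i'$ be mean zero functions carried by $[t_{i-1},t_i]\cap\psi^{-1}(S)$ and $[t_{i-1},t_i]\cap\psi^{-1}(S')$, respectively. Suppose that each of them satisfies $|y|\le1$ and $\int\dot y^2\,dt\le\kappa$ a.s. If $Z_i$ is $\cF_{t_i}$-measurable and $|Z_i|\le(y_iy_i')^2$, then
\[
\Big\|\Ave_{i}Z_i\Big\|^*_{\{\psi\}}\lesssim\kappa+\frac1{s^2u}.
\]
\end{lemma}

\subsection{Proof of Lemma~\ref{transfer}}

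Write $\|\cdot\|$ for $\|\cdot\|_{\phi,\Psi}$. Put $H=N^{20}$, $h=N^{21}$ and $u=\lceil hs^{-2}\rceil$. By (d) and averaging over subfamilies, we may assume that $\#\cI=h^2u$. Split $\cI$, in the order of time, into $h$ \emph{blocks}. Split each block into $u$ consecutive \emph{groups} of $h$ intervals.

\subsubsection{A penalty for irregularity}

For a group $G$, let $\nu_G$ be the empirical measure of the $h$ rescaled pairs of paths on the intervals of $G$. Thus $\nu_G(f\otimes z)=\Ave_{I\in G}f_I\otimes z_I$ is a kernel. Put $\Delta_G=\nu_G(\Delta)$ and
\begin{equation}\label{penalty}
V_G=N^5\sum_{f\in\cH}\big(\nu_G(f\otimes1)-\E f\big)^2+N^7\sum\nu_G(f\otimes z)^2\nu_G(f'\otimes z')^2 .
\end{equation}
The second sum runs over the quadruples in (R2), of which there are at most $2N^4$. If $\nu_G$ is not regular, then $V_G\ge N^3\ge|\Delta_G|$. Hence $|\Delta_G|\le\eta+V_G$ everywhere.

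Both $V_G$ and $\Delta_G$ have the form $\sum g_i\otimes z_i$, where $\sum\|z_i\|_\infty\le H$ and each $g_i$ is a product of at most four of the functions $f_I/N$ with $f\in\cH$, $I\in G$. Rounding the values of these functions gives a partition $\cP_G$ of the path space. It has at most $(3h)^{Nh}$ atoms, and each $f_I/N$ oscillates by at most $1/h$ on each atom.

Let $\widetilde V_G$ and $\widetilde\Delta_G$ be the conditional expectations with respect to $\cP_G$ in the first variable. This operation changes each $g_i$ by at most $4/h$. We still have $|\widetilde\Delta_G|\le\eta+\widetilde V_G$ and $0\le\widetilde V_G\le H$. Truncating at the level $\eta$, write
\[
\widetilde\Delta_G=\Delta_G'+\Delta_G'',\qquad|\Delta_G'|\le\eta,\qquad|\Delta_G''|\le\widetilde V_G .
\]

\subsubsection{A recursion}

Choose a group $G_i$ from the $i$-th block, independently and uniformly, for $1\le i\le h$. Let $\cP_i$ be the common refinement of $\cP_{G_1},\dots,\cP_{G_i}$. With $p'=N^{44}$, H\"older's inequality gives
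\[
\sum_{P\in\cP_i}\|1_P\|_p\le(3h)^{Nh^2/p'}\lesssim1 .
\]
Consider a kernel $\sigma=\sum_{P\in\cP_i}1_P\otimes\sigma_P$ with $|\sigma|\le1$, and a function $g$ depending only on the increments in $\bigcup_{I\in\cI}I$. By (a) and \eqref{narrow},
\begin{equation}\label{bounded}
\|\sigma\cdot(g\otimes z)\|\le\sum_P\|1_Pg\|_\phi\|z\|_\infty\lesssim\|g\|_\infty\|z\|_\infty .
\end{equation}
If $g$ is independent of $\cP_i$, then $\|g\|_\infty$ can be replaced here by $\|g\|_2$.

We now use a recursion of the kind found in constructive proofs of Paley's inequality (compare \cite{Fou}):
\[
\sigma_0=0,\qquad\sigma_i=(1-\widetilde V_{G_i}/H)\sigma_{i-1}+\Delta''_{G_i}/H .
\]
By induction, $|\sigma_i|\le1$ and $\sigma_i$ is $\cP_i$-measurable in the first variable. Summing the recursion gives
\[
\Ave_i\widetilde\Delta_{G_i}=\Ave_i\Delta'_{G_i}+\frac Hh\,\sigma_h+\Ave_i\sigma_{i-1}\widetilde V_{G_i}.
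\]
By \eqref{bounded}, the first two terms on the right have norm $O(\eta+1/N)$. By the same inequality, removing the tildes on both sides costs $O(H/h)=O(1/N)$. The mean of $\Ave_i\Delta_{G_i}$ over all choices of groups is $\Ave_{I\in\cI}\Delta_I$. So it remains to prove that, for fixed $G_1,\dots,G_{i-1}$ and $\sigma=\sigma_{i-1}$,
\begin{equation}\label{goal}
\Big\|\sigma\Ave_GV_G\Big\|\lesssim1/N,
\end{equation}
where $G$ runs over the groups of the $i$-th block.

\subsubsection{Estimate of the penalty}

A term of the first sum in \eqref{penalty} is $g\otimes1$, where $g=(\Ave_{I\in G}f_I-\E f)^2$. This function is independent of $\cP_{i-1}$, and $\|g\|_2\lesssim N^2/h$. So the first sum contributes $O(N^8/h)$ to \eqref{goal}.

Fix a quadruple from the second sum in which $f,f'$ have mean zero and are carried by $A\in\cA$. Take independent random signs $\epsilon_I,\epsilon_I'$ for the intervals of the $i$-th block, and put
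\begin{gather*}
R=\prod_I\Big(1+\frac{\epsilon_If_I+\epsilon_I'f_I'}{2N}\Big),\\
y_G=\frac1N\Ave_{I\in G}\epsilon_Iz_I,\qquad y_G'=\frac1N\Ave_{I\in G}\epsilon'_Iz'_I .
\end{gather*}
We have $0\le R\le2^{hu}$ and $\E R=1$, so $\|R\|_p\le2$ when $p'=hu$. By (b) and \eqref{narrow}, $\|R-1\|_\phi\lesssim1$. An atom $P\in\cP_{i-1}$ is determined before the $i$-th block starts, and therefore $\|1_P(R-1)\|_\phi=\|1_P\|_1\|R-1\|_\phi$. Together with \eqref{bounded}, this gives $\sum_P\|1_PR\|_\phi\lesssim1$.

By (c), Lemma~\ref{drift} applies to the functions $\sigma_P(y_Gy_G')^2$ with $\kappa=1/h$, for every $\psi\in\Psi$. Hence, for each choice of signs,
\begin{equation}\label{riesz}
\Big\|\sigma\Ave_G R\otimes(y_Gy_G')^2\Big\|\lesssim1/h .
\end{equation}
Expand $(y_Gy_G')^2$ as an average over quadruples of intervals in $G$, and take the expectation $\E_\epsilon$ over the signs. The terms with four distinct intervals are the same in the two kernels
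\[
16N^8\,\E_\epsilon\, R\otimes(y_Gy_G')^2\qquad\text{and}\qquad\nu_G(f\otimes z)^2\nu_G(f'\otimes z')^2 .
\]
The other terms form a fraction at most $6/h$ of the total. Since $\E_\epsilon R=1$, each of them has the form $g\otimes z''$ with $\|g\|_\infty\|z''\|_\infty\lesssim N^8$. By \eqref{bounded} and \eqref{riesz},
\[
\Big\|\sigma\Ave_G\nu_G(f\otimes z)^2\nu_G(f'\otimes z')^2\Big\|\lesssim N^8/h .
\]
For $f=f'=1$ the same bound follows by taking $R=1$ and all signs equal to $1$. The second sum in \eqref{penalty} thus contributes $O(N^7N^4N^8/h)=O(N^{-2})$. This proves \eqref{goal} and the lemma. \qed

\subsection{Proof of Lemma~\ref{drift}}\label{proofdrift}

For $f\in L^2$, consider the continuous planar martingale $F_t=\E((f,T_\psi f)\mid\cF_t)$. It satisfies $dF=\dot fv\,d\omega$ with $v=(1,\psi)$, and $\E|F_1|\le\|f\|_\psi$. Fix $i$ and put $\eps=\E|F_{t_i}|-\E|F_{t_{i-1}}|$. It is enough to prove that
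\begin{equation}\label{onestep}
\E|F_{t_i}|(y_iy_i')^2\lesssim\kappa\,\E|F_1|+\eps/s^2 .
\end{equation}
Indeed, the left side dominates $|\E fZ_i|$, and the numbers $\eps$ for different $i$ add up to at most $\E|F_1|$.

Let $e$ be the unit vector in the direction of $F_{t_{i-1}}$, or a fixed unit vector if $F_{t_{i-1}}=0$. The lines spanned by $(1,\beta)$ and $(1,\beta')$, with $\beta\in S$ and $\beta'\in S'$, make an angle of at least $s/2$. So for one of the sets $S,S'$ all the corresponding lines make an angle of at least $s/4$ with $\R e$. Let $y$ be the one of $y_i,y_i'$ that belongs to this set. This choice is $\cF_{t_{i-1}}$-measurable. Write $y(t)=\E(y\mid\cF_t)$ and $M_t=F_t\cdot e$.

Put $\delta=1-\cos(s/8)\gtrsim s^2$. Let $\tau$ be the first time in $[t_{i-1},t_i]$ at which $|F|-M\ge\delta|F|$, and let $\tau=t_i$ if there is none. On this interval $|F|-M$ is a nonnegative submartingale with final mean $\eps$. Therefore
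\[
\E|F_{t_i}|1_{\tau<t_i}\le\eps+\E M_\tau1_{\tau<t_i}\le\eps+\eps/\delta .
\]
Up to time $\tau$ we have $M\le|F|\le2M$. So it remains to estimate $\E M_\tau y(\tau)^2$.

Before time $\tau$, the vector $F$ is nonzero, and its line makes an angle of at least $s/8$ with $\R v$ wherever $\dot y\ne0$. Apply It\^o's formula to $|F|$, first stopping away from the origin and then using monotone convergence. We get
\[
\eps\ge\frac12\E\int_{t_{i-1}}^\tau\frac{\dot f^2|v|^2\sin^2\angle(F,v)}{|F|}\,dt
\gtrsim s^2\,\E\int_{t_{i-1}}^\tau1_{\dot y\ne0}\frac{\dot f^2}{M}\,dt .
\]
A second application of It\^o's formula gives
\begin{align*}
\E M_\tau y(\tau)^2&=\E\int_{t_{i-1}}^\tau\big(M\dot y^2+2y(t)\dot y\dot f\,v\cdot e\big)\,dt\\
&\le2\,\E\int_{t_{i-1}}^\tau M\dot y^2\,dt+2\,\E\int_{t_{i-1}}^\tau1_{\dot y\ne0}\frac{\dot f^2}{M}\,dt .
\end{align*}
Since $M$ is a martingale, the first expectation in the last line equals $\E M_\tau\int_{t_{i-1}}^\tau\dot y^2\,dt$, which is at most $\kappa\,\E|F_1|$. The second is $O(\eps/s^2)$. This proves \eqref{onestep}. \qed

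\section{Reasoning for a single interval}\label{single}

\subsection{Preparation}

Fix $l$ with $j=j(l)\ge2$, and write
\[
q=q_j,\qquad Q=Q_j,\qquad m=m_j,\qquad L=\log q,\qquad N=Q^{100}.
\]
Rescale an interval of generation $l-1$ to $[0,1]$. The $l$-th digit divides it into consecutive \emph{slots} $a\in[m]$, with colours $c(a)$. The partition $\cC_l$ divides the slot $a$ into sets $E_{a\lambda}$, $\lambda\in[n]$, where $n=\#\cC_l$. Since $Q^{10}\le n\le Q^{11}$, we have
\begin{equation}\label{sizes}
n\ge m^{100},\qquad(mn)^9\le N .
\end{equation}

For a colour $v$ and $\lambda\in[n]$, the \emph{class} $(v,\lambda)$ is the set $\bigcup_{c(a)=v}E_{a\lambda}$. Let $\cB$ be the partition into these $qn$ classes. Put $\cC=\cC_{l-1}$ and $D=\#\cC\ge q$. Each member of $\cC$ is a union of classes. In fact $\cC=\cB$ unless $l=(j-1)r+1$, and in that case $D=Q$.

Put $x_{a\lambda}=\tau_l(g_{E_{a\lambda}})$ and $x_C=\tau_{l-1}(g_C)$ for $C\in\cC$, and define
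\begin{gather*}
Y=Y^{l-1}=\frac1{\sqrt D}\sum_Cx_C,\qquad Y_a=\frac1{\sqrt n}\sum_\lambda x_{a\lambda},\\
\Delta=Y\otimes Y-\Ave_aY_a\otimes Y_a,\qquad e_C=x_C-\sqrt{\frac D{mn}}\sum_{E_{a\lambda}\subset C}x_{a\lambda}.
\end{gather*}
Then $\theta_{l-1}-\theta_l$ is the mean of $\Delta_I$ over the intervals of generation $l-1$. The function $e_C$ vanishes unless one of the Gaussian variables involved exceeds $L/10$ in absolute value. So $\E|e_C|\le1/N$ if $q_1$ is large.

Let $\cZ$ consist of the functions $x_{a\lambda}$, the products of four distinct ones, and the functions $|e_C|-\E|e_C|$. These are Lipschitz functions of the independent variables $g_{E_{a\lambda}}$, with partial derivatives bounded by $L^3$. By the Clark--Ocone formula, $|\dot z|\le L^3\sqrt{mn}\le N$ for $z\in\cZ$.

To define $\cH$, consider first a product of four distinct factors
\begin{equation}\label{word}
f=x_{a\lambda_1}x_{a\lambda_2}x_{a'\lambda_3}x_{a'\lambda_4},\qquad a<a'.
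\end{equation}
It has mean zero, it is carried by $E_{a'\lambda_3}\cup E_{a'\lambda_4}$, and $\|f\|_2\le1$. For $i=3,4$, let $f^{(i)}$ be the integral $\int1_{E_{a'\lambda_i}}\dot f\,d\omega$, stopped when its absolute value reaches $N/3$. By the inequalities of Doob and Cauchy--Schwarz,
\begin{equation}\label{halves}
\E|f-f^{(3)}-f^{(4)}|\le6/N .
\end{equation}
Let $\cH$ consist of all the functions $f^{(3)}$, $f^{(4)}$ and $|f-f^{(3)}-f^{(4)}|$, together with $x_{a\lambda}$, $x_{a\lambda}x_{b\mu}$, $x_C$, $|e_C|$, $Y_a$, $Y$ and $Y^2$. By \eqref{sizes}, the families $\cH$ and $\cZ$ satisfy the assumptions of Section~\ref{reduction}.

\begin{lemma}\label{comb}
Let $\nu$ be a regular measure for these data.
\begin{enumerate}
\item[(1)] If $\cA=\cB$, then $|\nu(\Delta)|\le q^{-1/20}$.
\item[(2)] If $l=(j-1)r+1$ and $\cA=\cC$, then $|\nu(Y\otimes Y)|\le q^{-1/20}$.
\end{enumerate}
\end{lemma}

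The proof occupies the next three subsections.

\subsection{Matching of the classes}

By (R1), we have $\nu(Y^2\otimes1)\le2$ and $\nu(|e_C|\otimes1)\le2/N$. Also, for any set $\Gamma$ of indices,
\begin{equation}\label{orth}
\nu\Big(\Big(\sum_{(a,\lambda)\in\Gamma}x_{a\lambda}\Big)^2\otimes1\Big)\le2\,\#\Gamma .
\end{equation}
By (R2) with $f=f'=1$, there is $C^*\in\cC$ such that $\nu(1\otimes|e_C|)\le2/N$ for all $C\ne C^*$.

Put $y_{b\mu}=x_{b\mu}(\omega')$ if $E_{b\mu}\not\subset C^*$, and $y_{b\mu}=0$ otherwise. In products with these functions, $x_{a\lambda}$ is evaluated at $\omega$. We have
\begin{align*}
Y(\omega)&=\frac1{\sqrt{mn}}\sum x_{a\lambda}+\frac1{\sqrt D}\sum_Ce_C(\omega),\\
Y(\omega')&=\frac1{\sqrt{mn}}\sum y_{b\mu}+\frac{x_{C^*}(\omega')}{\sqrt D}+\frac1{\sqrt D}\sum_{C\ne C^*}e_C(\omega').
\end{align*}
Consequently,
\begin{equation}\label{expand}
\nu(Y\otimes Y)=\frac1{mn}\sum_{a,\lambda,b,\mu}\nu(x_{a\lambda}y_{b\mu})+O(Lq^{-1/2}).
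\end{equation}
If we expand only the second factor, we get instead
\[
\nu(Y\otimes Y)=\frac1{\sqrt{Dmn}}\sum_{C,b,\mu}\nu(x_C(\omega)y_{b\mu})+O(Lq^{-1/2}).
\]
In case (2), condition (R2) shows that for each $C$ the terms of this sum are at most $1/N$ in absolute value, except for those with $E_{b\mu}$ in one class. A class contains at most $m$ sets $E_{b\mu}$. So $|\nu(Y\otimes Y)|\lesssim L^2\sqrt{Dm/n}+Lq^{-1/2}$. Since $D=Q$ and $n\ge Q^{10}$, part (2) follows.

From now on $\cA=\cB$. Call a class $B$ \emph{active} if $|\nu(x_{a\lambda}\otimes x_{b\mu})|>1/N$ for some $E_{a\lambda}\subset B$ and some $(b,\mu)$. Let $\pi(B)$ be the class containing this set $E_{b\mu}$. By (R2) it is uniquely determined, and
\begin{equation}\label{match}
|\nu(f\otimes z)|\le1/N
\end{equation}
whenever $f\in\cH$ has mean zero and is carried by $B$, while $z\in\cZ$ is carried by the complement of $\pi(B)$. Write $a\lambda\to b\mu$ if the class of $E_{a\lambda}$ is active and $\pi$ maps it to the class of $E_{b\mu}$. All other pairs contribute only $O(mn/N)$ to \eqref{expand} and to $\Ave_a\nu(Y_a\otimes Y_a)$.

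The terms of \eqref{expand} with $a=b$ give $\Ave_a\nu(Y_a\otimes Y_a)$, except for the missing terms with $E_{a\mu}\subset C^*$. There are $mn/D$ such pairs $(a,\mu)$, and for each $(a,\lambda)$ there is at most one $\mu$ with $a\lambda\to a\mu$. By \eqref{orth} and the Cauchy--Schwarz inequality, the missing terms with $a\lambda\to a\mu$ contribute at most
\[
\frac L{mn}\sqrt{2\cdot\frac{mn}D\cdot mn}\lesssim Lq^{-1/2}.
\]

Call a class \emph{heavy} if it has more than $n^{3/4}$ preimages under $\pi$. There are at most $qn^{1/4}$ heavy classes, and together they contain at most $mn^{1/4}$ sets $E_{b\mu}$. Redefine $y_{b\mu}=0$ for these sets. By \eqref{orth}, this changes the part of \eqref{expand} with $a\ne b$ by at most $L\sqrt{2m}\,n^{-1/4}$. We arrive at
\begin{equation}\label{offdiag}
\nu(\Delta)=\frac1m\sum_{a\ne b}\nu(M_{ab})+O(Lq^{-1/2}),\qquad
M_{ab}=\frac1n\sum_{\lambda,\mu:\ a\lambda\to b\mu}x_{a\lambda}y_{b\mu}.
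\end{equation}
In the last sum $\lambda$ determines $\mu$, so $|M_{ab}|\le L^2$.

\subsection{Crossing entries}

We say that the positions $(a,b)$ and $(a',b')$ \emph{cross} if $a<a'$ and $b>b'$. We claim that in this case
\begin{equation}\label{cross}
\nu(M_{ab}^2M_{a'b'}^2)\lesssim L^8n^{-1/4}.
\end{equation}
Expand the left side as $n^{-4}$ times a sum over $\lambda_1,\dots,\lambda_4$. Each term that is not identically zero is $\nu(f\otimes z)$, where
\[
f=x_{a\lambda_1}x_{a\lambda_2}x_{a'\lambda_3}x_{a'\lambda_4},\qquad z=x_{b\mu_1}x_{b\mu_2}x_{b'\mu_3}x_{b'\mu_4}.
\]
The heavy classes have been removed. So there are at most $6n^{15/4}$ terms in which two factors of $z$ belong to the same class. Each of them is bounded by $L^8$.

In every other term $f$ is as in \eqref{word}. Since $b>b'$, the function $z$ is carried by $E_{b\mu_1}\cup E_{b\mu_2}$. For $i=3,4$, the map $\pi$ sends the class carrying $f^{(i)}$ to the class of $E_{b'\mu_i}$, which does not meet this union. Now \eqref{match}, \eqref{halves} and (R1) give $|\nu(f\otimes z)|\lesssim L^4/N$. This proves \eqref{cross}.

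Call an entry \emph{large} if $|M_{ab}|>m^{-2}$. By \eqref{cross}, the event that two large entries cross has $\nu$-measure $O(L^8m^{12}n^{-1/4})$. By \eqref{sizes}, its contribution to \eqref{offdiag} is $O(L^{10}m^{13}n^{-1/4})=O(1/m)$. Any collection of entries that are not large also contributes at most $1/m$.

\subsection{Short and long columns}

Fix a pair of paths for which no large entries cross. For each $b$, let $S_b$ be the smallest interval of integers containing all $a\ne b$ with $M_{ab}$ large. We ignore the empty intervals. Then $\max S_b\le\min S_{b'}$ for $b<b'$. It remains to estimate
\begin{equation}\label{columns}
\frac1m\sum_b\sum_{a\in S_b,\ a\ne b}M_{ab}.
\end{equation}
Put $K=\lfloor q^{1/8}\rfloor$. Call the column $b$ \emph{short} if $\#S_b\le K^2$, and \emph{long} otherwise.

In each short column choose $a_b\in S_b\setminus\{b\}$ maximizing $|M_{ab}|$. The sequence $(a_b)$ is nondecreasing. Let $\sigma_\lambda(v)$ be the colour of the class $\pi(v,\lambda)$, chosen arbitrarily if $(v,\lambda)$ is not active. Then
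\[
|M_{ab}|\le L^2\Ave_\lambda1_{\{c(b)=\sigma_\lambda(c(a))\}}.
\]
Apply Lemma~\ref{string} to each $\sigma_\lambda$ and the pairs $(a_b,b)$. It shows that the short columns contribute at most $K^2L^2q^{-1/3}$ to \eqref{columns}.

Since $\sum_b(\#S_b-1)\le m$, there are at most $m/K^2$ long columns. Fix a grid of consecutive intervals $S\subset[m]$ with $K$ points each, independent of the paths. A long $S_b$ is a union of grid intervals and at most $2K$ further points. Discarding these points and restoring the diagonal entries changes \eqref{columns} by $O(L^2/K)$. Each grid interval $S$ lies in at most one $S_b$. For every $b$, the Cauchy--Schwarz inequality gives
\[
\Big|\sum_{a\in S}M_{ab}\Big|\le L\bigg(\frac1n\sum_{B\in\cB}\Big(\sum_{a\in S,\ \lambda:\ \pi(c(a),\lambda)=B}x_{a\lambda}\Big)^2\bigg)^{1/2}.
\]
The right side does not depend on $b$, and by \eqref{orth} its $\nu$-integral is at most $L\sqrt{2K}$. There are at most $m/K$ grid intervals. Collecting all the estimates, we obtain
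\[
|\nu(\Delta)|\lesssim Lq^{-1/2}+\frac1m+K^2L^2q^{-1/3}+\frac{L^2}K+\frac L{\sqrt K}\lesssim L^2q^{-1/16}.
\]
This proves Lemma~\ref{comb}. \qed

\subsection{The end of proof of Theorem~\ref{model}}

Let $\cI$ be the family of all intervals of generation $l-1$ with prescribed colours of the first $l-1$ digits. On their union $c_1,\dots,c_{j-1}$ are constant. So $\phi$ oscillates there by at most $2Q^{1-\gamma}\le Q^{-6400}=N^{-64}$, which is condition (a) of Lemma~\ref{transfer}. By \eqref{many}, condition (d) holds for every $s\ge\frac12Q^{-10\gamma}$. On each set $\bigcup_IB_I$, $B\in\cB$, the pair $(c_j,c_{j+1})$ is constant, and different classes give different pairs.

First take $\cA=\cB$, $\Psi=\{\phi_i:i>j\}$ and $s=\frac12Q^{-10\gamma}$. The numbers $Q_j^{-\gamma}c_j+Q_{j+1}^{-\gamma}c_{j+1}$ for different classes are distinct multiples of $2s$. The later terms of $\phi_i$ in \eqref{slopes} have a sum in $[0,s]$. This gives (c). The oscillation in (b) is at most $2Q^{100(1-\gamma)}\le s^2N^{-64}$. Apply Lemmas~\ref{transfer} and~\ref{comb}(1), and average over the families $\cI$. We get
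\[
\|\theta_{l-1}-\theta_l\|_{\phi,\{\phi_i:\,i>j\}}\lesssim q_j^{-1/20}.
\]
Summing over the $r$ values of $l$ with $j(l)=j$, and then over $j$, we obtain (ii).

Next let $l=(j-1)r+1$, and take $\cA=\cC$, $\Psi=\{\phi_j\}$ and $s=\frac12Q^{-\gamma-10}$. Condition (c) holds because of the last term of $\phi_j$. The oscillation in (b) is at most $2Q^{10(1-\gamma)}\le s^2N^{-64}$. Lemmas~\ref{transfer} and~\ref{comb}(2), applied to the kernel $Y\otimes Y$, give $\|\Theta_j\|_{\phi,\{\phi_j\}}\lesssim q_j^{-1/20}$. This proves (iii). \qed

\section{Passing from the martingale model to functions of bounded variation}

\subsection{Step slopes}

We realize each step slope by rapidly increasing frequencies, as in Bourgain's transference argument \cite{Bou}.

\begin{lemma}\label{realize}
There are linear maps $U_j:L^2\to C_c^\infty(\Omega)$ and $V_j:\BV^k(\Omega)\to L^2$, $j\ge2$, such that
\[
\|U_jf\|_{W^{k,1}}\lesssim\|f\|_{\phi_j},\qquad\sum_j\|V_ju\|_{\phi_j}\lesssim\|u\|_{\BV^k},\qquad V_iU_j=0\quad(i\ne j),
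\]
and $V_jU_jY\to Y$ in $L^2$ for each $Y\in\bigcup_i\cY_i$.
\end{lemma}

\begin{proof}
Choose disjoint balls $B_j\subset\Omega$ and fix $j$. Take $\chi,\tilde\chi\in C_c^\infty(B_j)$ with $\chi\ge0$, $\int\chi=1$, $0\le\tilde\chi\le1$, and $\tilde\chi=1$ on the support of $\chi$.

The slope $\psi=\phi_j$ takes constant values $\beta_1,\dots,\beta_n$ on consecutive intervals. Identify the space of paths on each of these intervals with $\T=\R/2\pi\mathbb Z$, as a probability space. Wiener space then becomes $\T^n$. The operator $T_{\psi^e}$ annihilates constants and multiplies the character with frequency $\alpha\ne0$ by $\beta(\alpha)^e$. Here $\beta(\alpha)=\beta_p$, where $p$ is the last index with $\alpha_p\ne0$.

Let $K$ be a product Fej\'er kernel, and put $\Phi f=K*f-\E f$. Then $\|\Phi f\|_\psi\le2\|f\|_\psi$. Choose the degree of $K$ so that $\|\Phi^2Y-Y\|_2\le1/j$ for $Y\in\bigcup_{i\le j}\cY_i$. For a large number $R$, define $\Xi:\R^d\to\T^n$ and $\xi_\alpha\in\R^d$ by
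\[
\Xi(x)=\big(R^p(x_1+\beta_px_2)\big)_{p\le n},\qquad\xi_\alpha=\sum_p\alpha_pR^p(1,\beta_p,0,\dots,0).
\]
For $\alpha\ne0$ we have $|\xi_{\alpha,1}|\to\infty$ and $t_\alpha=\xi_{\alpha,2}/\xi_{\alpha,1}\to\beta(\alpha)$ as $R\to\infty$. By the Riemann--Lebesgue lemma,
\begin{equation}\label{equi}
\int\chi\,(G\circ\Xi)\,dx\to\E G\qquad(G\in C(\T^n)),
\end{equation}
and the convergence is uniform on compact subsets of $C(\T^n)$. Put
\begin{gather*}
U_jf(x)=\chi(x)\sum_{\alpha\ne0}\widehat{\Phi f}(\alpha)\frac{\exp(i\xi_\alpha\cdot x)}{(i\xi_{\alpha,1})^k},\\
V^eu(\vartheta)=\int\tilde\chi(x)K(\vartheta-\Xi(x))\,d(\partial_1^{k-e}\partial_2^eu)(x)\quad(0\le e\le k),\qquad V_j=V^0 .
\end{gather*}

Up to errors that are uniformly $o(1)\|f\|_1$ as $R\to\infty$, the derivative $\partial_1^kU_jf$ equals $\chi\,(\Phi f)\circ\Xi$, and $\partial_1^{k-e}\partial_2^eU_jf$ equals $\chi\,(T_{\psi^e}\Phi f)\circ\Xi$ for $1\le e\le k$. All other derivatives of order at most $k$ are $o(1)\|f\|_1$. Since $\Phi$ has finite rank, \eqref{equi} gives, for large $R$,
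\[
\|U_jf\|_{W^{k,1}}\lesssim\|f\|_\psi,\qquad\|V_jU_jf-\Phi^2f\|_2\le\|f\|_2/j .
\]

Clearly $\|V^eu\|_1\le|D^ku|(B_j)$. For $e<k$, let $g=\partial_1^{k-1-e}\partial_2^eu\in\BV(\Omega)$. The operator $\partial_2-t_\alpha\partial_1$ annihilates $\exp(-i\xi_\alpha\cdot x)$. So integration by parts gives, for $\alpha\ne0$,
\[
\widehat{V^{e+1}u}(\alpha)-t_\alpha\widehat{V^eu}(\alpha)=-\widehat K(\alpha)\int\exp(-i\xi_\alpha\cdot x)\,g\,(\partial_2-t_\alpha\partial_1)\tilde\chi\,dx .
\]
One more integration by parts shows that this is $o(1)\|u\|_{\BV^k}$. Only finitely many $\alpha$ occur, and hence
\[
\|T_{\psi^e}V^0u-(V^eu-\E V^eu)\|_1=o(1)\|u\|_{\BV^k}\qquad(1\le e\le k).
\]
For large $R$ we conclude that $\|V_ju\|_\psi\lesssim|D^ku|(B_j)+2^{-j}\|u\|_{\BV^k}$. Since the balls are disjoint, all the assertions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Compose the maps of Lemma~\ref{realize} with the given factorization. We may then regard $U_j$ as taking values in $X$ and $V_j$ as defined on $X$. Constants may now depend on the factorization.

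For $f\in L^2$, let $Uf\in X^{**}$ be the weak$^*$ limit of $U_jf$ along a fixed free ultrafilter. Since $\phi_j\to\phi$ uniformly, we have $\|f\|_{\phi_j}\to\|f\|_\phi$, and so $\|Uf\|\lesssim\|f\|_\phi\lesssim\|f\|_2$. For $z\in L^\infty$, define $\Lambda_jz\in X^*$ by $(\Lambda_jz)(x)=\sum_{i\ge j}\E(zV_ix)$. By Lemma~\ref{realize},
\begin{equation}\label{lambda}
\|\Lambda_jz\|\lesssim\|z\|^*_{\{\phi_i:\,i\ge j\}},\qquad\|(\Lambda_j-\Lambda_{j+1})z\|\lesssim\|z\|^*_{\{\phi_j\}},
\end{equation}
and $\langle UY,\Lambda_jY\rangle=\E Y^2\ge\frac12$ for $Y\in\cY_j$.

For a kernel $\Theta=\sum f_i\otimes z_i$ and a linear map $\Lambda:L^\infty\to X^*$, write $[\Theta,\Lambda]=\sum\langle Uf_i,\Lambda z_i\rangle$. For a bounded operator $S$ on $X^*$, put $t_j(S)=[\Theta_j,S\Lambda_j]$. Then
\[
t_j(S)-t_{j+1}(S)=[\Theta_j,S(\Lambda_j-\Lambda_{j+1})]+[\Theta_j-\Theta_{j+1},S\Lambda_{j+1}].
\]
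Choose nearly optimal representations of the kernels in Theorem~\ref{model}(ii) and (iii). By \eqref{lambda}, there are finite subsets $K_j$ of the unit ball of $X^*$ and a summable sequence $(\eta_j)$, both independent of $S$, such that
\[
|t_j(S)-t_{j+1}(S)|\le\eta_j\max_{y\in K_j}\|Sy\| .
\]
Take positive numbers $\delta_j\to0$ with $\sum\eta_j/\delta_j<\infty$. The set $\mathcal K=\{0\}\cup\Lambda_2(\cY_2)\cup\bigcup_j\delta_jK_j$ is compact. The limit $t(S)=\lim_jt_j(S)$ exists, and there is a constant $C_0$ such that
\begin{equation}\label{final}
|t(S)|\le C_0\sup_{y\in\mathcal K}\|Sy\|\quad\text{for all }S,\qquad t(\mathrm{Id})\ge\tfrac12 .
\end{equation}

Let $Sy=x^{**}(y)x^*$ be an operator of rank one, with $\|x^{**}\|,\|x^*\|\le1$. The functional $f\mapsto\langle Uf,x^*\rangle$ is bounded on $L^2$. By Bessel's inequality and Theorem~\ref{model}(i),
\[
|t_j(S)|\le\Ave_{Y\in\cY_j}\|\Lambda_jY\|\,|\langle UY,x^*\rangle|\lesssim(\#\cY_j)^{-1/2}\max_{Y\in\cY_j}\|Y\|_\infty\to0 .
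\]
So $t$ vanishes on all finite rank operators. By \eqref{final}, every such operator $S$ satisfies $\sup_{y\in\mathcal K}\|y-Sy\|\ge1/(2C_0)$. Hence $X^*$ fails AP. \qed

\end{document}
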